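\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Iwaniec--Sarnak exponents in rank two]{Iwaniec--Sarnak exponents for the Siegel modular space of rank two}
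\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an $L^2$-normalized Hecke--Maa{\ss} form for $\Sp_4(\Z)$ with Laplace eigenvalue $\lambda$. We prove that $F\ll(1+\lambda)^{13/14+\eps}$ on compact sets. This raises the saving in a theorem of Blomer and Pohl from the stated value $10^{-6}$ to any number below $1/14$. For a density one set of cusp forms we obtain the exponent $7/8$. Both results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

The sup-norm of an $L^2$-normalized Laplace eigenfunction measures how much of its mass can gather near one point. Consider a locally symmetric space of dimension $n$ and rank $r$, and let $F$ be an eigenfunction of all invariant differential operators, with Laplace eigenvalue $\lambda_F$. On a compact subset $\Omega$, Sarnak's bound \cite{Sa} reads
\begin{equation}\label{generic}
\|F|_\Omega\|_\infty\ll_\Omega(1+\lambda_F)^{(n-r)/4}.
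\end{equation}
In general $\Omega$ cannot be omitted \cite{BT}. If the space is arithmetic and $F$ is also a Hecke eigenfunction, a smaller exponent is expected. For arithmetic surfaces, Iwaniec and Sarnak \cite{IS} replaced $1/4$ by $5/24$, and they noted that $3/16$ is admissible if the Hecke eigenvalues are not unusually small.

We are concerned with
\[
G=\Sp_4(\R),\qquad \Gamma=\Sp_4(\Z),
\]
acting on the Siegel upper half space $\mc H$ of rank two. Here the exponent in \eqref{generic} is $1$. By a \emph{joint eigenfunction} we mean an eigenfunction of the invariant differential operators and of the Hecke algebra. For such functions Blomer and Pohl \cite{BP} obtained the exponent $1-\delta$ with an unoptimized $\delta>10^{-6}$. Power savings have since been found for $\mathrm{SL}_3$ \cite{HNRR}, for $\mathrm{PGL}_n$ \cite{BM,Gi}, and for most quasi-split groups \cite{Ma2}. The last result includes $\Sp_4$, with an unspecified exponent. We know of no published improvement of the numerical value in \cite{BP}. Our main result is the counterpart in rank two of the exponent $5/24$.

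\begin{theorem}\label{thm1}
Let $\Omega\subseteq\Gamma\backslash\mc H$ be compact and let $\eps>0$. Every $L^2$-normalized joint eigenfunction $F\in L^2(\Gamma\backslash\mc H)$ satisfies
\[
\|F|_\Omega\|_\infty\ll_{\Omega,\eps}(1+\lambda_F)^{13/14+\eps}.
\]
\end{theorem}

The counterpart of $3/16$ is $7/8$, and we reach it for almost all cusp forms. Write $p^{3/2}\lambda_1(p,F)$ for the eigenvalue of the usual Hecke operator $T(p)$ on $F$.

\begin{theorem}\label{thm2}
\begin{enumerate}[{\rm (a)}]
\item In the situation of Theorem~\ref{thm1}, let $L\ge2$ and $L^8\ge1+\lambda_F$. Then
\[
\|F|_\Omega\|_\infty\Bigl(\frac1L\sum_{L<p\le2L}|\lambda_1(p,F)|\Bigr)^2\ll_{\Omega,\eps}L^{7+\eps}.
\]
\item Let $\mc F$ be an orthonormal basis of the cuspidal subspace consisting of joint eigenfunctions, ordered by Laplace eigenvalue. There is a subset $\mc F'\subseteq\mc F$ of density one such that, for every compact $\Omega$ and every $\eps>0$,
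\[
\|F|_\Omega\|_\infty\ll_{\Omega,\eps}(1+\lambda_F)^{7/8+\eps}\qquad(F\in\mc F').
\]
\end{enumerate}
\end{theorem}

\begin{remarks}
\begin{enumerate}[(1)]
\item Theorem~\ref{thm1} has the same hypotheses as the theorem of \cite{BP}. In particular, $F$ may be residual or non-tempered, and its spectral parameter may be close to a wall.
\item The exponents can be explained as follows. Put $T=(1+\lambda_F)^{1/2}$ and amplify with operators of degree about $p^d$ at the primes $p\asymp L$. After taking absolute values in the pre-trace formula, the identity and the elements in general position contribute $T^4/L+T^2L^d$ to the bound for $|F|^2$. One can always amplify with $d\le6$, and usually with $d=3$. These values give $13/14$ and $7/8$. The corresponding expression for surfaces is $T/L+T^{1/2}L^d$, where $d=2$ and $d=1$ give $5/24$ and $3/16$. Our task is to show that the elements in special position contribute no more than this.
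\item We do not obtain $7/8$ for every form, because we cannot exclude that $\lambda_1(p,F)$ is very small for most primes in the relevant range. The conjectural exponent for tempered forms is $\eps$, which remains far out of reach.
\end{enumerate}
\end{remarks}

We follow the amplification method of \cite{IS,BP}, with three further ingredients.

The first is a bound for spherical functions that uses all four positive roots. For regular spectral parameters such a bound is due to Marshall \cite{Ma1}. We obtain the required uniformity from a first order system of differential equations along a ray. Systems of this kind have been used for the rational Dunkl kernel in \cite{RJ,La,CLWW}.

The second, and the main one, is Proposition~\ref{count}, which counts three families of rational symplectic similitudes very close to a maximal compact subgroup. For two families we recover a similitude from its component in $\mf{sp}_4$. For the third we combine the integrality of minors with a packing argument in $U(2)$. The use of the geometry of numbers in this subject goes back to \cite{HT}, and the idea of trapping Hecke returns in a rational subgroup occurs in \cite{BM,Ma2}.

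Finally, we count the more distant returns, in particular those near the walls, by positivity and the spectral gap for Hecke operators \cite{COU}. A related spectral treatment of a counting problem on $\mathrm{GL}_3$ appears in \cite{BHMM}.

\section{Spherical functions}

\subsection{Notation}
Let $J=\left(\begin{smallmatrix}&I_2\\-I_2&\end{smallmatrix}\right)$ be the matrix defining $G$, and let $K=G\cap O(4)\cong U(2)$, so that $\mc H=G/K$. The Lie algebras are $\mf g$ and $\mf k$. On $\mf a=\{\diag(t_1,t_2,-t_1,-t_2)\}$ we take the positive roots $t_1\pm t_2$, $2t_1$, $2t_2$, with half-sum $\varrho$ and Weyl group $W$. If $x\in K\exp(H)K$, where $H\in\mf a$ has $t_1\ge t_2\ge0$, we put
\[
\delta(x)=t_1,\qquad \eta(x)=\min(t_2,t_1-t_2).
\]
These measure the distance of $H$ from the origin and from the walls. Let
\[
B(\delta,\eta)=\{x\in G:\delta(x)\le\delta,\ \eta(x)\le\eta\},\qquad B(\delta)=B(\delta,\delta).
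\]
Since $e^{\pm t_1},e^{\pm t_2}$ are the singular values of $x$, we have
\begin{equation}\label{triangle}
B(\rho)B(\delta,\eta)\cup B(\delta,\eta)B(\rho)\subseteq B(\delta+\rho,\eta+2\rho).
\end{equation}
The radial density of Haar measure is $\prod_{\alpha>0}\sinh\alpha(H)$. Hence for bounded $\delta,\eta$,
\begin{equation}\label{volume}
\vol B(\delta)\asymp\delta^6,\qquad \vol B(\delta,\eta)\ll\delta^4\eta^2.
\end{equation}

We parametrize the spherical functions $\varphi_\nu$, $\nu\in\mf a_\C^*$, so that the tempered ones have $\nu\in\mf a^*$. As $-1\in W$, every bi-$K$-invariant function $f$ satisfies $f(x^{-1})=f(x)$. Its spherical transform is $\wt f(\nu)=\int_Gf\varphi_{-\nu}$. With suitable measures, the inversion formula is
\begin{equation}\label{inversion}
f(x)=\int_{\mf a^*}\wt f(\nu)\varphi_\nu(x)\frac{d\nu}{|\mathbf c(\nu)|^2},\qquad |\mathbf c(\nu)|^{-2}\ll\|\nu\|^3s(\nu),
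\end{equation}
where $s(\nu)=\min_\alpha|\nu(\alpha^\vee)|$; see \cite[Chapter IV]{He} and \cite[Section 3]{BP}. A joint eigenfunction $F\in L^2(\Gamma\backslash\mc H)$ has a spectral parameter $\mu$ with
\[
F*f=\wt f(\mu)F,\qquad \|\Ima\mu\|\le\|\varrho\|,\qquad 1+\|\mu\|^2\asymp1+\lambda_F.
\]

\subsection{A decay estimate}

\begin{prop}\label{spherical}
For $\nu\in\mf a^*$ and $x\in B(1)$ we have
\[
\varphi_\nu(x)\ll(1+\|\nu\|\delta(x))^{-1}(1+s(\nu)\delta(x))^{-1/2}(1+s(\nu)\eta(x))^{-1/2}.
\]
\end{prop}

\begin{proof}
By continuity we may take $x=\exp H$ with $H$ regular. By \cite[Theorem 3.15]{Op} and \cite[Part I, Chapter 5]{HS}, there is a real analytic function $\mc G$ on $\mf a$ such that $\mc G(0)=1$, $\varphi_\nu(\exp H)=\frac18\sum_{w\in W}\mc G(wH)$, and
\[
\partial_Y\mc G+\sum_{\alpha>0}\frac{\alpha(Y)}{1-e^{-2\alpha}}(\mc G-\mc G\circ r_\alpha)=(i\nu+\varrho)(Y)\,\mc G\qquad(Y\in\mf a).
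\]
Here $r_\alpha$ is the reflection in $\alpha$. For $0<t\le1$ put $z_w(t)=\mc G(twH)$ and $E=\sum_w|z_w|^2$. For bounded $b\ne0$ we have $b/(1-e^{-2tb})=1/(2t)+O(1)$. Therefore
\[
z_w'=i\nu(wH)z_w-\frac1{2t}\sum_{\alpha>0}(z_w-z_{r_\alpha w})+O(E^{1/2}).
\]
The $z_w$ solve a linear system and $E(0)=8$, so $E$ never vanishes. Put
\[
y_{w,\alpha}=z_{r_\alpha w}\overline{z_w}/E,\qquad \omega_{w,\alpha}=\nu(r_\alpha wH)-\nu(wH)=-\nu(\alpha^\vee)\alpha(wH).
\]
Then $|y_{w,\alpha}|\le1$, and
\begin{equation}\label{energy}
\frac{E'}E=-\frac1t\Bigl(4-\sum_{w,\alpha}\Rea y_{w,\alpha}\Bigr)+O(1),\qquad y_{w,\alpha}'=i\omega_{w,\alpha}y_{w,\alpha}+O(1/t).
\end{equation}
If $|\omega_{w,\alpha}|>1$, the second formula and integration by parts give
\[
\int_{1/|\omega_{w,\alpha}|}^1y_{w,\alpha}(t)\,\frac{dt}t\ll1.
\]
When integrating the first formula in \eqref{energy}, we may thus keep only the terms with $t|\omega_{w,\alpha}|<1$. This condition is invariant under $w\mapsto r_\alpha w$. Let $n_w(t)$ be the number of $\alpha>0$ for which it fails. From $2\Rea y_{w,\alpha}\le(|z_w|^2+|z_{r_\alpha w}|^2)/E$ we get
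\[
4-\sum_{t|\omega_{w,\alpha}|<1}\Rea y_{w,\alpha}\ge\sum_wn_w(t)\frac{|z_w|^2}E\ge\min_wn_w(t).
\]
Consequently $\log E(1)\le O(1)-\int_0^1\min_wn_w(t)\,dt/t$.

Any two positive roots are linearly independent. Hence three of the numbers $|\nu(\alpha^\vee)|$ are $\gg\|\nu\|$, and three of the numbers $|\alpha(wH)|$ are $\gg\delta(x)$. For each $w$, the four numbers $|\omega_{w,\alpha}|$ are therefore bounded below, in some order, by
\[
b_1=b_2=c\|\nu\|\delta(x),\qquad b_3=cs(\nu)\delta(x),\qquad b_4=cs(\nu)\eta(x),
\]
with an absolute $c>0$. Thus $n_w(t)\ge\#\{j:tb_j\ge1\}$ and $E(1)\ll\prod_j(1+b_j)^{-1}$. As $|\varphi_\nu(x)|^2\le E(1)$, the proposition follows.
\end{proof}

\section{Hecke operators}

Let $S(m)=\{M\in\Mat_4(\Z):M^\top JM=mJ\}$, and let $\wt\Gamma$ be the subgroup $\bigcup_{m\ge1}m^{-1/2}S(m)$ of $G$. We regard a Hecke operator as a real bi-$\Gamma$-invariant function $\A$ on $\wt\Gamma$, supported on finitely many double cosets and acting by
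\[
(\A F)(x)=\sum_{\gamma\in\Gamma\backslash\wt\Gamma}\A(\gamma)F(\gamma x).
\]
These operators are self-adjoint and commute, and composition corresponds to convolution. \emph{Inequalities between Hecke operators always refer to their values on $\wt\Gamma$.} We write $\lambda(\A,F)$ for the eigenvalue on $F$, $\deg\A$ for the eigenvalue on the constants, and $\|\A\|_0$ for the operator norm on the orthogonal complement of the constants.

For a prime $p$ and integers $a,b\ge0$, let $\tau_{a,b}(p)$ be $p^{-(3a+4b)/2}$ times the characteristic function of
\[
\Gamma\,p^{-(a+2b)/2}\diag(1,p^b,p^{a+2b},p^{a+b})\,\Gamma.
\]
Then $\deg\tau_{a,b}(p)\asymp p^{(3a+4b)/2}$. We abbreviate
\[
\tau_1=\tau_{1,0},\qquad\tau_2=\tau_{0,1},\qquad\tau_3=\tau_{2,0},\qquad\lambda_j(p,F)=\lambda(\tau_j(p),F).
\]
The classical formula for $T(p)^2$ (see \cite[Section 4]{BP}) becomes
\begin{equation}\label{relation}
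\tau_1^2=\tau_3+(1+p^{-1})\tau_2+c_p,\qquad c_p=(1+p^{-1})(1+p^{-2}).
\end{equation}
In particular
\begin{equation}\label{large}
\max_{1\le j\le3}|\lambda_j(p,F)|\ge1/4.
\end{equation}

The Satake transform of $\tau_{a,b}(p)$ is the character of $\Sp_4(\C)$ of highest weight $(a+b,b)$, plus a combination of characters of lower weights whose coefficients are bounded independently of $p$ \cite[Sections 3--4]{Gr}. So $\tau_{a,b}\tau_{a',b'}$ equals $\tau_{a+a',b+b'}$ plus operators of lower weights, with bounded nonnegative coefficients. The dominant weights below $(4,0)$ form the chain $(3,1)$, $(2,2)$, $(2,0)$, $(1,1)$, $(0,0)$. Using $\tau_{2,1}\le\tau_2\tau_3$, $\tau_{0,2}\le\tau_2^2$ and \eqref{relation}, we find
\begin{equation}\label{squares}
\tau_2^2\ll\tau_{0,2}+\tau_1^2,\qquad \tau_3^2\ll\tau_{4,0}+\tau_2\tau_3+\tau_2^2+\tau_1^2.
\end{equation}

We also need a spectral gap. By \cite[Theorem 1.1]{COU}, applied with the two long positive roots, averaging over the double coset of $\diag(p^i,p^j,p^{-i},p^{-j})$, $i,j\ge0$, has norm $O_{i,j}(p^{-i-j})$ on the complement of the constants. Together with \eqref{relation} this yields
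\begin{equation}\label{gap}
\|\tau_2(p)\|_0+\|\tau_3(p)\|_0\ll p,\qquad\|\tau_1(p)\|_0\ll p^{1/2}.
\end{equation}

Every $\gamma\in\Sp_4(\Q)$ lies in a double coset $\Gamma\diag(d_1,d_2,d_1^{-1},d_2^{-1})\Gamma$ with unique positive integers $d_2\mid d_1$. We call $d_1$ the \emph{denominator} and $d_1d_2$ the \emph{height} of $\gamma$. On the supports of $\tau_2(p)$ and $\tau_{0,2}(p)$ the height is $p$ and $p^2$, respectively. On the supports of $\tau_3(p)$ and $\tau_{4,0}(p)$ the denominator is $p$ and $p^2$. The product of double cosets at distinct primes is a single double coset, and both invariants are multiplicative.

\section{Pre-trace formula and amplification}

We lift $\Omega$ to a compact subset of $G$ and fix $g\in\Omega$. Implied constants may depend on $\Omega$ and $\eps$. Let $F$ be an $L^2$-normalized joint eigenfunction with spectral parameter $\mu$, and let $T\ge16$ satisfy $T^2\ge1+\lambda_F$. We write $U\preccurlyeq V$ if $U\ll T^\eps V$ for all $\eps>0$.

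For a real, bounded, compactly supported, bi-$K$-invariant function $f$ put $P_f(x)=\sum_{\gamma\in\Gamma}f(g^{-1}\gamma x)$. Unfolding in $L^2(\Gamma\backslash G)$ gives
\begin{equation}\label{unfold}
\langle F,P_f\rangle=\wt f(\mu)F(g),\qquad
\langle\A P_{f_1},P_{f_2}\rangle=\sum_{\gamma\in\wt\Gamma}\A(\gamma)(f_1*f_2)(g^{-1}\gamma g).
\end{equation}

\subsection{The test function}
Let $\psi$ be the Fourier transform of a smooth even probability density on $\mf a$, chosen so that $\psi\ge0$ on $\mf a^*$. We take the support of the density so small that $|\psi(\nu)-\psi(\Rea\nu)|\le1/16$ for $\|\Ima\nu\|\le\|\varrho\|$. Then
\[
h(\nu)=\sum_{w\in W}\psi(w\nu-\Rea\mu)
\]
satisfies $\Rea h(\mu)\ge1/2$. By the Paley--Wiener theorem, $h=\wt f_0$ for a real smooth function $f_0$, which we may assume to be supported in $B(1/2)$. Let $f=f_0*f_0$.

Since $s(\nu)\ll\|\nu\|$, Proposition~\ref{spherical} shows that for $x\in B(1)$
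\[
|\mathbf c(\nu)|^{-2}\varphi_\nu(x)\ll\|\nu\|^4(1+\|\nu\|\delta(x))^{-3/2}(1+\|\nu\|\eta(x))^{-1/2}.
\]
The right side increases with $\|\nu\|$, and $\wt f=h^2$ decays rapidly away from the Weyl orbit of $\Rea\mu$. So \eqref{inversion} gives
\begin{equation}\label{kernel}
f(x)\ll T^4(1+T\delta(x))^{-3/2}(1+T\eta(x))^{-1/2}.
\end{equation}
Let $\A',\A$ be Hecke operators with $|\A'|\le\A$. By \eqref{unfold} and the Cauchy--Schwarz inequality we have the amplified pre-trace inequality
\begin{equation}\label{pretrace}
\tfrac14|\lambda(\A',F)F(g)|^2\le\|\A'P_{f_0}\|^2\le\sum_{\gamma\in\wt\Gamma}\A^2(\gamma)|f(g^{-1}\gamma g)|,
\end{equation}
where $\A^2$ is the square in the Hecke algebra.

\subsection{Reduction to close returns}
For $\A\ge0$ and $0<\rho\le1$ define
\[
\mc N(\A;\delta,\eta)=\sum_{g^{-1}\gamma g\in B(\delta,\eta)}\A(\gamma),\qquad
u_\rho=(\vol B(\rho))^{-1/2}P_{\mathbf 1_{B(\rho)}}.
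\]
By \eqref{unfold},
\begin{equation}\label{close}
0\le\langle\A u_\rho,u_\rho\rangle\le\mc N(\A;2\rho,2\rho).
\end{equation}
In particular $\|u_\rho\|\ll1$.

\begin{lemma}\label{walls}
For $\A\ge0$ and $0<\eta\le\rho\le\delta\le1$ we have
\begin{align}
\mc N(\A^2;\delta,\eta)&\ll(\delta/\rho)^4\|\A u_\rho\|^2,\label{wall1}\\
\mc N(\A^2;\delta,\eta)&\ll\delta^4\rho^2(\deg\A)^2+(\delta/\rho)^2\|\A\|_0^2.\label{wall2}
\end{align}
\end{lemma}

\begin{proof}
Put $u=u_\rho$ and $\chi=\mathbf 1_{B(3\delta,5\rho)}$, so that $\|\chi\|_1\ll\delta^4\rho^2$. By \eqref{triangle}, the function $\mathbf 1_{B(\rho)}*\chi*\mathbf 1_{B(\rho)}$ equals $(\vol B(\rho))^2$ on $B(\delta,\eta)$. Hence \eqref{unfold} and \eqref{volume} give
\[
\mc N(\A^2;\delta,\eta)\ll\rho^{-6}\langle\A^2(u*\chi),u\rangle=\rho^{-6}\langle(\A u)*\chi,\A u\rangle.
\]
Young's inequality proves \eqref{wall1}.

For \eqref{wall2} we separate the constant functions. The integrals of $u$ and $u*\chi$ are $O(\rho^3)$ and $O(\delta^4\rho^5)$, which accounts for the first term. The orthogonal complement contributes at most $\rho^{-6}\|\A\|_0^2\|u*\chi\|\|u\|$. Now $0\le u*\chi\ll\rho^3P_{\chi'}$ with $\chi'=\mathbf 1_{B(4\delta,7\rho)}$. At each point the sum defining $P_{\chi'}$ has $O(1)$ nonzero terms, so $\|P_{\chi'}\|\ll\|\chi'\|_2\ll\delta^2\rho$. This gives the second term.
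\end{proof}

\begin{prop}\label{criterion}
Let $\A\ge0$, $D>0$ and $1\le Y\le T^{1/2}$, and let $0<c\le1$ depend only on $\Omega$. Suppose that
\begin{gather*}
(\deg\A)^2\ll DT^2,\qquad\|\A\|_0^2\ll DY^2,\\
\|\A u_\rho\|^2\preccurlyeq D(1+T\rho)^{2/3}\quad\text{for }0<\rho\le cY/T.
\end{gather*}
Then $|\lambda(\A',F)F(g)|^2\preccurlyeq DT^4$ whenever $|\A'|\le\A$.
\end{prop}

\begin{proof}
By \eqref{kernel}, \eqref{pretrace} and a dyadic decomposition, it is enough to prove
\begin{equation}\label{goal}
\mc N(\A^2;\delta,\eta)\preccurlyeq D(T\delta)^{3/2}(T\eta)^{1/2}\qquad(1/T\le\eta\le\delta\le1).
\end{equation}
Suppose first that $T\eta\le cY$ and $T\delta\le Y^{4/3}$. We use \eqref{wall1} with $\rho=\min(\delta,cY/T)$. If $\rho=\delta$, the count is $\preccurlyeq D(T\delta)^{2/3}$. Otherwise it is
\[
\preccurlyeq D(T\delta)^4Y^{-10/3}\le D(T\delta)^{3/2}.
\]

In the remaining case we have $Y^2\ll(T\delta)^{3/2}(T\eta)^{1/2}$. We use \eqref{wall2} with $\rho=\min(\delta,\max(\eta,T^{-1/4}))$ and obtain
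\[
D^{-1}\mc N(\A^2;\delta,\eta)\ll T^2\delta^4\eta^2+T^{3/2}\delta^4+Y^2+Y^2T^{1/2}\delta^2.
\]
Since $Y^2\le T$, each term is $O((T\delta)^{3/2}(T\eta)^{1/2})$. This proves \eqref{goal}.
\end{proof}

\subsection{The amplifiers}
The last hypothesis of Proposition~\ref{criterion} will come from the following counting result, whose proof occupies Section~\ref{dioph}.

\begin{prop}\label{count}
There is $c=c(\Omega)>0$ with the following property. Let $X\ge1$ and $0<\delta\le c/X$. Among the elements of $\wt\Gamma\cap gB(\delta)g^{-1}$ there are
\begin{enumerate}[{\rm (a)}]
\item $O(X^{4+\eps})$ in $\bigcup_{m\le X^2}m^{-1/2}S(m)$;
\item $O(X^\eps(X^3+X^5\delta))$ in $\Sp_4(\Q)$ with denominator at most $X$;
\item $O(X^{5/2}+X^4\delta)$ in $\Sp_4(\Q)$ with height at most $X$.
\end{enumerate}
\end{prop}

Let $2\le L\le T$. From now on $p,q$ run over the primes in $(L,2L]$. Put
\[
\A_j=\sum_p\tau_j(p)\qquad(j=1,2,3).
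\]

\begin{lemma}\label{moments}
With $c$ as in Proposition~\ref{count}, let $0<\rho\le c/(8L^2)$. Then
\[
\|\A_ju_\rho\|^2\preccurlyeq L(1+L^3\rho)\quad(j=1,2,3),\qquad\|\A_1^2u_\rho\|^2\preccurlyeq L^2.
\]
\end{lemma}

\begin{proof}
Write $u=u_\rho$. We expand each square and apply \eqref{close} and Proposition~\ref{count}. By \eqref{relation},
\[
\A_1^2\ll\Bigl(\sum_{p\ne q}\tau_1(p)\tau_1(q)+\A_3\Bigr)+\A_2+L.
\]
The bracket takes values $O(L^{-3})$ and is supported on the set in (a) with $X=2L$. The operator $\A_2$ takes values $O(L^{-2})$ and is supported on the set in (c) with $X=2L$. Hence
\[
\|\A_1u\|^2\preccurlyeq L^{-3}L^4+L^{-2}(L^{5/2}+L^4\rho)+L\ll L.
\]
Next, \eqref{squares} gives
\begin{align*}
\A_2^2&\ll\Bigl(\sum_{p\ne q}\tau_2(p)\tau_2(q)+\sum_p\tau_{0,2}(p)\Bigr)+\A_1^2,\\
\A_3^2&\ll\Bigl(\sum_{p\ne q}\tau_3(p)\tau_3(q)+\sum_p\tau_{4,0}(p)\Bigr)+\A_2\A_3+\A_2^2+\A_1^2.
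\end{align*}
The brackets take values $O(L^{-4})$ and $O(L^{-6})$. They are supported on the sets in (c) and (b), respectively, with $X=4L^2$. Therefore
\begin{align*}
\|\A_2u\|^2&\preccurlyeq L^{-4}(L^5+L^8\rho)+L,\\
\|\A_3u\|^2&\preccurlyeq L^{-6}(L^6+L^{10}\rho)+\|\A_2u\|\|\A_3u\|+\|\A_2u\|^2+L.
\end{align*}
This proves the first assertion.

For the second, let $\mc D=\sum_p\tau_1(p)^2\ll\A_3+\A_2+L$. What we have shown implies $\|\mc Du\|\preccurlyeq L$. We have $\A_1^4\le\mc B+6\mc D\A_1^2$, where $\mc B$ collects the products over four distinct primes. It takes values $O(L^{-6})$ and is supported on the set in (a) with $X=4L^2$. Thus $\|\A_1^2u\|^2\preccurlyeq L^2+L\|\A_1^2u\|$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}
Take $T=16(1+\lambda_F)^{1/2}$ and
\[
L=T^{2/7},\qquad D=L,\qquad Y=T/L^2=L^{3/2}.
\]
For $j=1,2,3$ we have $(\deg\A_j)^2\ll L^8=DT^2$, and $\|\A_j\|_0^2\ll L^4=DY^2$ by \eqref{gap}. Moreover $L^3\rho\le(T\rho)^{2/3}$ for $\rho\le L^{-2}$. By Lemma~\ref{moments}, Proposition~\ref{criterion} applies to $\A_j$. We choose $\A'=\sum_p\mathrm{sgn}(\lambda_j(p,F))\tau_j(p)$ and get
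\[
|F(g)|\sum_p|\lambda_j(p,F)|\preccurlyeq T^2L^{1/2}\qquad(j=1,2,3).
\]
Adding these inequalities and using \eqref{large}, we conclude that $F(g)\preccurlyeq T^2L^{-1/2}=T^{13/7}$. \qed

\subsection{Proof of Theorem~\ref{thm2}}
For (a), take $T=L^4$, $D=Y=L^2$ and $\A=\A_1^2$. Then $(\deg\A)^2\ll L^{10}=DT^2$ and $\|\A\|_0^2\ll L^6=DY^2$. By Lemma~\ref{moments} we may apply Proposition~\ref{criterion} with $\A'=(\sum_p\mathrm{sgn}(\lambda_1(p,F))\tau_1(p))^2$. This gives $|F(g)|(\sum_p|\lambda_1(p,F)|)^2\preccurlyeq L^9$, which is the claim.

For (b), keep $T=L^4$ and let $\mc F(T)=\{F\in\mc F:1+\lambda_F\le T^2\}$. By the Weyl law \cite{Do,LV} we have $\#\mc F(T)\asymp T^6$ for large $T$. Let $\rho$ be a small absolute multiple of $1/T$. Harish-Chandra's integral formula shows that $\Rea\varphi_\mu\ge1/2$ on $B(\rho)$ for the parameters $\mu$ of all $F\in\mc F(T)$. By \eqref{unfold} and Bessel's inequality,
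\begin{equation}\label{bessel}
\sum_{F\in\mc F(T)}|\lambda(\A,F)F(g)|^2\ll T^6\|\A u_\rho\|^2.
\end{equation}
This holds for all $\A$ and all $g\in G$, with an absolute implied constant.

Put $\sigma(p)=\tau_1(p)^2-c_p$. By \eqref{relation} we have $0\le\sigma(p)\le\tau_3(p)+2\tau_2(p)$. Since $u_\rho\ge0$ and $L^3\rho\ll1$, Lemma~\ref{moments} gives, for $g\in\Omega$ and large $T$,
\[
\sum_p\|\sigma(p)u_\rho\|^2\le\Bigl\|\sum_p\sigma(p)u_\rho\Bigr\|^2\preccurlyeq L.
\]
Define
\[
R(F)=\Bigl(\sum_p(\lambda_1(p,F)^2-c_p)\Bigr)^2+\sum_p(\lambda_1(p,F)^2-c_p)^2.
\]
Then \eqref{bessel} yields $\sum_{F\in\mc F(T)}R(F)\int_\Omega|F|^2\preccurlyeq T^6L$ for every compact $\Omega\subseteq\Gamma\backslash\mc H$.

Fix $0<\kappa<1$. The forms $F\in\mc F(T)$ with $R(F)>L^{1+\kappa}$ have total mass $o(T^6)$ on each compact set. By Lemma~\ref{tight} in the appendix, their number is $o(T^6)$. All other forms satisfy
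\[
\sum_p\lambda_1(p,F)^2\gg L/\log L,\qquad\sum_p\lambda_1(p,F)^4\ll L^{1+\kappa}
\]
once $L$ is large. For these, H\"older's inequality gives $\sum_p|\lambda_1(p,F)|\gg_\kappa L^{1-\kappa}$, and (a) gives $\|F|_\Omega\|_\infty\ll_{\Omega,\kappa}L^{7+3\kappa}$.

We let $T$ run through the powers of $2$. It follows that $\|F|_\Omega\|_\infty\ll_{\Omega,\kappa}(1+\lambda_F)^{7/8+\kappa}$ outside a set $\mc E_\kappa\subseteq\mc F$ which has density zero and does not depend on $\Omega$. By a diagonal argument, some set of density zero contains all but finitely many elements of each $\mc E_{1/j}$, $j\ge2$. Its complement is the required $\mc F'$. \qed

\section{Diophantine analysis}\label{dioph}

We now prove Proposition~\ref{count}. The constant $c$ is taken sufficiently small in terms of $\Omega$, and the implied constants in the estimates used to choose it do not depend on $c$.

\subsection{Preliminaries}
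For a matrix $M$ let $|M|$ be the Hilbert--Schmidt norm of $g^{-1}Mg$. It is comparable with the standard norm, uniformly in $g\in\Omega$. Put $K_g=gKg^{-1}$ and $\mf k_g=g\mf kg^{-1}$. To each $\gamma\in gB(\delta)g^{-1}$ we attach an element $k_\gamma\in K_g$ with $\gamma=k_\gamma+O(\delta)$. If $\gamma_1,\gamma_2\in gB(\delta)g^{-1}$ and $\sigma=\gamma_1^{-1}\gamma_2$, then the singular values show that $|\sigma|^2=4+O(\delta^2)$. Hence
\begin{equation}\label{trace}
|\gamma_1-\gamma_2|^2\asymp|\sigma-1|^2=2(4-\Tr\sigma)+O(\delta^2).
\end{equation}

\begin{lemma}\label{lattice}
Let $\Lambda$ be a lattice in a Euclidean space of bounded dimension, whose nonzero vectors have length $\gg1$. Let $U$ be a subspace of dimension $d\ge1$, let $C$ be a constant, and for $X\ge1$, $0<\delta\le1/X$ put
\[
\mc C=\{x:|x|\le CX,\ \dist(x,U)\le C\delta X\}.
\]
Let $V$ be the span of $\mc C\cap\Lambda$, let $H\gg1$ be the covolume of $V\cap\Lambda$, and let $\vartheta$ be the largest distance from $U$ of a unit vector in $V$. Then
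\[
\#(\mc C\cap\Lambda)\ll\begin{cases}X^{d-1}+X^{d+1}\delta,&\dim V\ne d,\\ X^dH^{-1}\min(1,\delta/\vartheta),&\dim V=d.\end{cases}
\]
\end{lemma}

\begin{proof}
The lattice points of the symmetric convex body $\mc C\cap V$ span $V$, so their number is $O(\vol(\mc C\cap V)/H)$. The volume is $O(X^{\dim V})$. If $\dim V=d$, slicing parallel to a vector that realizes $\vartheta$ gives also $O(X^d\delta/\vartheta)$. If $\dim V=d+j$ with $j\ge1$, then $\dim(V\cap U^\perp)\ge j$, and the volume is $O(X^d(\delta X)^j)=O(X^{d+1}\delta)$.
\end{proof}

Let $M^*=J^{-1}M^\top J$. Each $M\in\Mat_4(\R)$ decomposes uniquely as
\[
M=a+v+\xi,\qquad a\in\R,\quad v^*=v,\quad\Tr v=0,\quad\xi^*=-\xi.
\]
Here $\xi\in\mf g$, and a direct calculation shows that $v^2$ is scalar. If $M$ is integral, so are $4a$, $4v$ and $2\xi$. For $M\in S(m)$, adding the equations $MM^*=M^*M=m$ gives
\begin{equation}\label{xi}
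\xi^2=(a^2+v^2-m)+2av.
\end{equation}
Thus $2av$ is the traceless part of $\xi^2$. We call $M$ \emph{degenerate} if $av=0$.

Now let $M\in S(m)$ with $m\le X^2$, and suppose that $\gamma=m^{-1/2}M\in gB(\delta)g^{-1}$. Since $k-k^*=k-k^{-1}\in\mf k_g$ for $k\in K_g$, the matrix $2\xi$ belongs to the set
\[
\Xi=\mc C\cap\Lambda\quad\text{of Lemma~\ref{lattice}, with}\quad\Lambda=\mf g\cap\Mat_4(\Z),\quad U=\mf k_g,\quad d=4.
\]
By \eqref{xi} and the divisor bound, $\xi$ determines a nondegenerate $M$ up to $O(X^\eps)$ choices. So
\begin{equation}\label{nondeg}
\#\{\text{nondegenerate }M\}\ll X^\eps\#\Xi.
\end{equation}

To locate the degenerate $M$, consider $k\in K_g\cong U(2)$ with eigenvalues $e^{i\theta_1},e^{i\theta_2}$. Its components satisfy
\[
2|a(k)v(k)|=|\cos^2\theta_1-\cos^2\theta_2|=|\sin(\theta_1+\theta_2)\sin(\theta_1-\theta_2)|.
\]
This is a Lipschitz function of $k$, and it is $O(1/X)$ at $k_\gamma$ if $M$ is degenerate. By Weyl's integration formula, the set where it is $O(1/X)$ has measure $O(X^{-1+\eps})$. As $\dim K=4$, we obtain:
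\begin{equation}\label{cover}
\text{for degenerate $M$, the $k_\gamma$ lie in $O(X^{3+\eps})$ balls of radius $c/X$ in $K_g$.}
\end{equation}

\subsection{Proof of Proposition~\ref{count}(a)}
Lemma~\ref{lattice} gives $\#\Xi\ll X^4$, so \eqref{nondeg} handles the nondegenerate matrices. If $k_\gamma$ lies in the ball of \eqref{cover} with centre $k$, then $M$ is an integral matrix within distance $O(1)$ of the segment $\{tk:0\le t\le X\}$. There are $O(X)$ such matrices for each ball. \qed

\subsection{Proof of Proposition~\ref{count}(b)}
If $\gamma$ has denominator $n\le X$, we take $M=n\gamma\in S(n^2)$.

We begin with the degenerate matrices. Suppose that $\gamma_1,\gamma_2$, with denominators $n_1,n_2$, belong to the same ball in \eqref{cover}. By \eqref{trace} we have $4-\Tr(\gamma_1^{-1}\gamma_2)\ll c^2/X^2$. This number lies in $(n_1n_2)^{-1}\Z$, so it vanishes. A second use of \eqref{trace} gives $|\gamma_1-\gamma_2|\ll\delta$. We now apply Lemma~\ref{lattice} to the vectors $(n,n\gamma)\in\Z\oplus\Mat_4(\Z)$, with $U=\R\cdot(1,\gamma_1)$. If $\dim V=1$, the ball accounts for a single $\gamma$. Otherwise it accounts for $O(1+X^2\delta)$. The total is $O(X^{3+\eps}(1+X^2\delta))$, as claimed.

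For the nondegenerate matrices we may assume, by \eqref{nondeg}, that $\#\Xi>C_1(X^3+X^5\delta)$ with a large constant $C_1$. Lemma~\ref{lattice} then forces
\[
\dim V=4,\qquad H\ll X/C_1,\qquad\vartheta H\ll1/(C_1X).
\]
In particular $\vartheta H^2\ll C_1^{-2}$.

We claim that $V$ is a Lie subalgebra of $\mf g$. Choose a basis $\xi_1,\dots,\xi_4$ of $V\cap\Lambda$ with $\prod|\xi_i|\ll H$. For $i\ne j$ we have
\[
\dist([\xi_i,\xi_j],\mf k_g)\ll\vartheta|\xi_i||\xi_j|\ll\vartheta H.
\]
As $\dim V=\dim\mf k_g$, every unit vector in $\mf k_g$ is within $\vartheta$ of $V$. So we also have $\dist([\xi_i,\xi_j],V)\ll\vartheta H$. If this bracket were not in $V$, it would generate with $V\cap\Lambda$ a sublattice of $\Lambda$ of rank five and covolume $O(\vartheta H^2)$. This is impossible for large $C_1$, and the claim follows.

Since $V$ is close to $\mf k_g$, it is nonabelian and the trace form is negative definite on it. Hence $V\cong\mf{su}(2)\oplus\R$. The algebra $[V,V]$ generates a compact subgroup of $G$, so it equals $h[\mf k,\mf k]h^{-1}$ for some $h\in G$. Its centralizer in $\mf g$ is $\R hJh^{-1}$, which must therefore be the centre of $V$. The centre is cut out by linear equations with integer coefficients of size $X^{O(1)}$. Thus it is spanned by an integral matrix $Z$ of size $X^{O(1)}$. Being a multiple of $h^{-\top}h^{-1}$, the integral matrix $Q=JZ$ is symmetric and definite.

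Let $M$ be nondegenerate. Then $Z$ commutes with $\xi\in V$, hence with $v$ by \eqref{xi}, and hence with $M$. So the exact equation $M^\top QM=n^2Q$ holds. The first two columns $r,s$ of $M$ satisfy
\[
r^\top Qr=n^2Q_{11},\qquad r^\top Js=0,\qquad r^\top Qs=n^2Q_{12},\qquad s^\top Qs=n^2Q_{22}.
\]
We count the solutions as in \cite[Section 7]{BP}. It is shown there that a quadratic polynomial in two variables, with definite quadratic part and integer coefficients of size $X^{O(1)}$, has $O(X^\eps)$ integral zeros. There are $O(X^3)$ choices for $n$ and two coordinates of $r$, and then $O(X^\eps)$ choices for $r$. The two linear conditions on $s$ are independent, because $r^\top Jr=0\ne r^\top Qr$. They confine $s$ to an affine lattice of rank two with a parametrization of size $X^{O(1)}$. The last equation then leaves $O(X^\eps)$ choices for $s$.

Finally, $r$ and $s$ determine $M$. Indeed, the plane $P$ spanned by the first two basis vectors is isotropic for $J$. As $Q$ is definite, this implies $\R^4=P\oplus ZP$, and $M$ commutes with $Z$. So there are $O(X^{3+\eps})$ nondegenerate matrices. \qed

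\subsection{Proof of Proposition~\ref{count}(c)}
Let $\mc S$ be the set to be counted. If $\gamma$ has height $h$, then all its minors, of every order, lie in $h^{-1}\Z$. By Laplace expansion, the minors of $\gamma_1-\gamma_2$ lie in $(h_1h_2)^{-1}\Z$ when $\gamma_1,\gamma_2$ have heights $h_1,h_2$. Considering the minors of order four and two, we find $c_0=c_0(\Omega)>0$ such that, for $\gamma_1,\gamma_2\in\mc S$,
\begin{align}
|\gamma_1-\gamma_2|\le c_0X^{-1/2}&\quad\Longrightarrow\quad\det(\gamma_1-\gamma_2)=0,\label{minor4}\\
|\gamma_1-\gamma_2|\le c_0X^{-1}&\quad\Longrightarrow\quad\rk(\gamma_1-\gamma_2)\le1.\label{minor2}
\end{align}
Conversely, if $\rk(\gamma_1-\gamma_2)\le1$, then $\gamma_1^{-1}\gamma_2$ fixes a hyperplane and has determinant $1$. Its trace is then $4$, so $|\gamma_1-\gamma_2|\ll\delta$ by \eqref{trace}. For $c$ small in terms of $c_0$, it follows that $\rk(\gamma_1-\gamma_2)\le1$ is an equivalence relation on $\mc S$. Its classes have diameter $O(\delta)$ and mutual distance at least $c_0/X$.

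\smallskip
\emph{Step 1. There are $O(X^{5/2})$ classes.} Cover $K_g$ by $O(X^2)$ balls of radius $c_0X^{-1/2}/4$. Suppose that $\gamma_1,\gamma_2$ are inequivalent and that $k_{\gamma_1},k_{\gamma_2}$ lie in the same ball. Write the eigenvalues of $k_{\gamma_1}^{-1}k_{\gamma_2}$ in $U(2)$ as $e^{i\theta_1},e^{i\theta_2}$, with $|\theta_2|\le|\theta_1|\ll c_0X^{-1/2}$. By \eqref{minor4}, the matrix $\gamma_1^{-1}\gamma_2$ has a fixed vector, so $|\theta_2|\ll\delta$. By \eqref{minor2} we have $|\theta_1|\gg c_0/X$. Therefore $|\theta_1+\theta_2|\gg1/X$.

Thus, for inequivalent $\gamma$ attached to one ball, the complex determinants of the $k_\gamma\in U(2)$ are $\gg1/X$ apart. They lie in an arc of length $O(X^{-1/2})$. Each ball therefore meets $O(X^{1/2})$ classes.

\smallskip
\emph{Step 2. The size of a class.} Consider a class with at least two elements, one of which is $\gamma_0$. Its elements have the form $\gamma_0(1+RJ)$, with $R$ symmetric of rank at most one. Two such matrices $R$ are proportional if their difference has rank at most one. So the class lies on an affine line in $\Mat_4(\R)$, and all its elements agree on a rational hyperplane $P\subseteq\R^4$. Let $H$ be the covolume of the rank three lattice
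\[
\Lambda_0=\{(x,\gamma_0x):x\in P\}\cap\Z^8.
\]
Any two elements of $\mc S$ whose graphs contain $\Lambda_0$ are equivalent. Hence $\Lambda_0$ determines the class.

Let $\gamma_1\ne\gamma_2$ lie in the class. The integral points on the graph of $\gamma_i$ form a lattice of covolume $O(X)$, because its projection to $\Z^4$ has index equal to the height of $\gamma_i$. This lattice is $\Lambda_0+\Z(x_i,\gamma_ix_i)$ for some $x_i$ with $0<\dist(x_i,P)\ll X/H$. Consider the bilinear form
\[
b(x,y)=(\gamma_1x)^\top J\gamma_2y-x^\top Jy=(\gamma_1x)^\top J(\gamma_2-\gamma_1)y.
\]
It is nonzero, has norm $O(|\gamma_1-\gamma_2|)$, and vanishes if $x\in P$ or $y\in P$. So $b(x_1,x_2)$ is a nonzero integer, and
\[
1\ll(X/H)^2|\gamma_1-\gamma_2|.
\]
As the class lies on a segment of length $O(\delta)$, it has $O(X^2\delta/H^2)$ elements.

\smallskip
\emph{Step 3. Summation.} Counting reduced bases shows that $\Z^8$ has $O(H^{8+\eps})$ sublattices of rank three and covolume at most $2H$. We sum over $H=1,2,4,\dots$ and use Step~1 both for the singletons and for the larger classes. The result is
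\[
\#\mc S\ll X^{5/2}+\sum_H\min(H^{8+\eps},X^{5/2})\frac{X^2\delta}{H^2}\ll X^{5/2}+X^{31/8+\eps}\delta,
\]
which is slightly stronger than claimed. \qed

\section{Appendix: Mass in the cusp}

In the proof of Theorem~\ref{thm2}(b) we used that cusp forms lose no mass on average. This is close to the work of Donnelly \cite{Do}, and we include a proof.

\begin{lemma}\label{tight}
For each $\kappa>0$ there is a compact set $\Omega\subseteq\Gamma\backslash\mc H$ such that, for all large $T$,
\[
\sum_{F\in\mc F(T)}\int_{(\Gamma\backslash\mc H)\setminus\Omega}|F|^2\le\kappa T^6.
\]
\end{lemma}

\begin{proof}
Write $G=NAK$ and $\Gamma_N=\Gamma\cap N$. We cover $\Gamma\backslash\mc H$ by a Siegel set. It consists of points $g=na$, where $n$ lies in a compact set that surjects onto $\Gamma_N\backslash N$, and the values $y_1,y_2$ of the simple roots at $a$ are $\gg1$. The invariant measure is $\prod_{\alpha>0}a^{-\alpha}\,dn\,da$.

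Let $\rho\asymp1/T$ be as in \eqref{bessel}. If $\gamma\in\Gamma\cap gB(2\rho)g^{-1}$, then a $\Gamma_N$-translate of $\gamma g$ lies in a fixed larger Siegel set. By the Siegel finiteness property, these $\gamma$ lie in $O(1)$ cosets $\Gamma_N\gamma_0$. Two of them in the same coset differ by an element $\nu\in\Gamma_N$ with $g^{-1}\nu g\in B(4\rho)$. The $\alpha$-coordinate of $\log(n^{-1}\nu n)$ is then $O(a^\alpha/T)$. It differs from the $\alpha$-coordinate of $\log\nu$ by a function of the coordinates at lower roots. Choosing the coordinates in increasing order leaves $O(\prod_{\alpha>0}(1+a^\alpha/T))$ possibilities for $\nu$. So \eqref{bessel} and \eqref{close}, with $\A=1$, give
\[
\sum_{F\in\mc F(T)}|F(na)|^2\ll T^6\prod_{\alpha>0}(1+a^\alpha/T).
\]
We have $\prod_{\alpha>0}(a^{-\alpha}+T^{-1})\ll(y_1y_2)^{-1}+T^{-1}$. Hence the total mass in the range $Y\le\max(y_1,y_2)\le T^2$ is $O(T^6/Y+T^5\log^2T)$.

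Now suppose that $y_i>T^2$. Let $N_i$ be the unipotent radical of the maximal parabolic subgroup for which $N_i$ contains the $i$-th simple root group. Conjugation by $g^{-1}$ contracts the Lie algebra of $N_i$ by a factor $O(T^{-2})$. A cusp form has mean zero over the compact manifold $(\Gamma\cap N_i)\backslash N_i$. The Poincar\'e inequality on this manifold gives
\[
\int_{(\Gamma\cap N_i)\backslash N_i}|F(ug)|^2du\ll T^{-4}\int_{(\Gamma\cap N_i)\backslash N_i}|\nabla F(ug)|^2du.
\]
We integrate over the remaining variables. A Siegel set covers $\Gamma\backslash\mc H$ with bounded multiplicity, so each $F\in\mc F(T)$ has mass $O(T^{-4}\lambda_F)=O(T^{-2})$ in the range $y_i>T^2$. These ranges contribute $O(T^4)$ in total. The lemma follows on taking $Y$ large.
\end{proof}

\end{document}
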